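\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On Seshadri constants of Enriques surfaces}
\author{Claude}
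\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J28 (14C20)}
\keywords{Enriques surface, half-fiber, isotropic sequence, Seshadri constant, Nagata's conjecture}

\begin{abstract}
We prove the analogue of Nagata's conjecture on a very general Enriques surface for every polarization and every even number $r\ge4$ of points. For the sextic and Fano polarizations we prove it for all $r\ge 1$. In particular, their Seshadri constants at a very general point are $\sqrt6$ and $\sqrt{10}$.
\end{abstract}

\maketitle

\section{Introduction}

We work over the complex numbers, and $X$ always stands for an Enriques surface.

A curve $F$ on $X$ is a \emph{half-fiber} if $|2F|$ is an elliptic pencil. Half-fibers $F_1,\dots,F_c$ form a \emph{$c$-sequence} if any two of them have intersection number $1$. Such sequences govern the projective models of $X$, which is the reason for studying their existence and extendability \cite{Cossec,CD,MMV}. For instance, Enriques' sextic model comes from the sum of a $3$-sequence, and the Fano model in $\IP^5$ comes from one third of the sum of a $10$-sequence.

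One may ask to what extent half-fibers also govern local positivity. For an ample class $L$, let $\Phi(L)$ be the minimum of $L.F$ over all half-fibers $F$.

\begin{definition}
The \emph{Seshadri constant} of $L$ at distinct points $x_1,\dots,x_r\in X$ is
\[
\eps(L;x_1,\dots,x_r)=\inf_C\frac{L.C}{\sum_i\mult_{x_i}C},
\]
where $C$ runs over the curves through at least one of the points. We write $\eps(L;r)$ for its value at $r$ very general points.
\end{definition}

Equivalently, this is the largest $t$ such that $L-t\sum E_i$ is nef on the blow-up of the points, the $E_i$ being the exceptional curves. The behaviour at the worst point of $X$ is well understood.

\begin{theorem}[Szemberg \cite{Szemberg}, Galati--Knutsen \cite{GK}]\label{thm:known}
The number $\inf_{x\in X}\eps(L;x)$ is rational. If $X$ is very general, it equals $\Phi(L)$.
\end{theorem}

At very general points there are two obvious upper bounds: a member of $|2F|$ passes through $x_1$, and a nef class has non-negative square. The analogue of Nagata's conjecture \cite{Nagata} for $X$ is the assertion that there is no other obstruction, that is,
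\begin{equation}\label{eq:formula}
\eps(L;r)=\min\Big\{2\Phi(L),\ \sqrt{L^2/r}\Big\}.
\end{equation}
Our main results are the next two theorems. Both are proved in Section~\ref{sec:proofs}.

\begin{theorem}\label{thm:main}
Let $L$ be any ample class on a very general Enriques surface. Then \eqref{eq:formula} holds in each of the following cases:
\begin{enumerate}
\item $r$ is even and $r\ge4$,
\item $r=2$ and $L^2\ge2\Phi(L)^2$,
\item $r\ge1$ is arbitrary and $L^2\ge4r\Phi(L)^2$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:sequences}
Let $(F_1,\dots,F_{10})$ be a $10$-sequence on a very general Enriques surface. Then \eqref{eq:formula} holds for every $r\ge1$ if $L$ is one of the following classes:
\begin{enumerate}
\item $L=F_1+\dots+F_c$ with $2\le c\le10$,
\item $L=aF_1+bF_2$ with $a,b\ge1$.
\end{enumerate}
In particular, $\eps(F_1+\dots+F_c;r)=\sqrt{c(c-1)/r}$.
\end{theorem}

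\begin{remark}
Hwang and Keum \cite{HK} for $r=1$, and Syzdek and Szemberg \cite{SS} for $r\ge2$, showed that a Seshadri constant on a surface is computed by a fibration once it is smaller than $\sqrt{L^2/r}$ by a definite factor. The closest earlier result is the theorem of the recent preprint \cite{OpenAI}, by which $\eps(L;r)=\sqrt{L^2/r}$ on any polarized surface for all sufficiently large $r$. The threshold there necessarily depends on $L$. Theorem~\ref{thm:main} treats all polarizations at once, starting from four points, and Theorem~\ref{thm:sequences} reaches a single point.

Our starting point is that every ample class on an unnodal Enriques surface is a multiple of a half-fiber plus a nef class of square zero. The problem can therefore be moved to the normal bundle of the half-fiber without any loss of volume. There we degenerate theta series to monomials which fill a triangle depending on a real parameter. For Theorem~\ref{thm:sequences}(1), we first specialize to a surface on which the $10$-sequence degenerates completely.

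Degeneration to the normal cone is a standard tool in this subject (see \cite{Biran}), and Lemma~\ref{lem:triangle} is a bound of the kind used by Dumnicki \cite{Dumnicki} and Ito \cite{Ito}. To our understanding, degenerating theta series with a real parameter is also an idea of the recent work on Nagata's conjecture to which \cite{OpenAI} belongs. We claim no priority for these devices, and we prove every form of them that we use.
\end{remark}

Theorem~\ref{thm:sequences} contrasts with the rationality statement of Theorem~\ref{thm:known}.

\begin{corollary}\label{cor:irrational}
Let $x$ be a very general point of a very general Enriques surface $X$.
\begin{enumerate}
\item The Seshadri constant at $x$ of a sextic polarization $F_1+F_2+F_3$ is $\sqrt6$, and that of a Fano polarization $\frac13(F_1+\dots+F_{10})$ is $\sqrt{10}$.
\item Every real quadratic field is generated by $\eps(L;x)$ for some ample class $L$.
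\item The boundary of the nef cone of the blow-up of $X$ at $x$ contains the cone over an arc of a smooth conic.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:main} gives an inequality of the same shape as Nagata's.

\begin{corollary}\label{cor:nagata}
Let $x_1,\dots,x_r$ be very general points of a very general Enriques surface, with $r\ge4$ even. Every irreducible curve $C$ which is not contained in a fiber of an elliptic fibration satisfies
\[
\sum_{i=1}^r\mult_{x_i}C\le\sqrt{r\,C^2}.
\]
\end{corollary}

We expect \eqref{eq:formula} to hold on a very general Enriques surface for all $L$ and $r$. For arbitrary $L$, we do not prove this when $r$ is odd or $r=2$.

\section{Preliminaries}

Section~\ref{sec:isotropic} recalls what we need about the lattice $\Num(X)$. Section~\ref{sec:general} reduces our theorems to multiplicity bounds on special Enriques surfaces, and these surfaces are constructed in Section~\ref{sec:special}.

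\subsection{Isotropic sequences}\label{sec:isotropic}

We refer to \cite{BHPV,CD} for the following facts. The lattice $\Num(X)$ is isometric to $E_{10}=U\oplus E_8(-1)$. The \emph{positive cone} is the component of $\{v\in\Num(X)_\IR: v^2>0\}$ containing the ample classes. The normal bundle $\cO_F(F)$ of a half-fiber has order $2$.

The surface $X$ is \emph{unnodal} if it contains no $(-2)$-curve, and a very general $X$ is unnodal. In this case every effective divisor is nef and every class in the positive cone is ample. For every ample class $L$ one has \cite[Corollary~2.7.1]{CD}
\begin{equation}\label{eq:phi}
\Phi(L)^2\le L^2.
\end{equation}

An \emph{isotropic $c$-sequence} is a tuple $(f_1,\dots,f_c)$ of primitive classes in the closure of the positive cone with $f_i.f_j=1-\delta_{ij}$. We call an isometry \emph{positive} if it preserves the positive cones.

\begin{lemma}\label{lem:transitive}
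Let $c\in\{1,2,10\}$. Given isotropic $c$-sequences on two Enriques surfaces $X$ and $X'$, there is a positive isometry $\Num(X)\to\Num(X')$ mapping one to the other.
\end{lemma}

\begin{proof}
If $c\le2$, the sequence is part of a standard basis of a hyperbolic plane, whose orthogonal complement is $E_8(-1)$. If $c=10$, it spans a lattice with cyclic discriminant group of order $9$. The only unimodular overlattice is obtained by adjoining $\frac13\sum f_i$.
\end{proof}

\subsection{Very general surfaces}\label{sec:general}

If $k$ is even, the linear system $|kL|$ depends only on the numerical class of $L$.

\begin{definition}
Let $L\in\Num(X)$ and $r\ge1$. A pair $(k,M)$ of positive integers with $k$ even is \emph{admissible} for $(L,r)$ if, for every choice of $r$ distinct points of $X$, some member of $|kL|$ has multiplicity at least $M$ at each of them.
\end{definition}

The $r$-tuples for which such a member exists form a closed set. Hence $(k,M)$ is admissible as soon as such a member exists for a very general $r$-tuple.

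\begin{lemma}\label{lem:nef}
Let $L$ be ample and $m=\sqrt{L^2/r}$. If $M\le km$ for every pair $(k,M)$ which is admissible for $(L,r)$, then $\eps(L;r)=m$.
\end{lemma}

\begin{proof}
On the blow-up of $r$ very general points, the class $D=L-m\sum E_i$ satisfies $D^2=0$ and $D.L>0$. Suppose that $D.C<0$ for some curve $C$. For small $\delta>0$, the class $D-\delta C$ has positive square and positive intersection with $L$, so it is big. Hence $D$ is big, and so is $L-m'\sum E_i$ for some rational $m'>m$. This yields an admissible pair $(k,km')$, a contradiction. Thus $D$ is nef.
\end{proof}

A \emph{marking} of $X$ is an isometry $\Num(X)\to E_{10}$ sending the positive cone to a fixed half-cone. The Kuranishi space of $X$ is smooth, and all line bundles extend over it. We use the following standard consequence of the Torelli theorem and the description of the image of the period map: any two marked Enriques surfaces are connected by a chain of deformations of marked Enriques surfaces (see \cite{BP,Namikawa,GH}).

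Fix $v\in E_{10}$ and integers $r,k,M$. By semicontinuity, the marked surfaces on which $(k,M)$ is admissible for $(v,r)$ form a closed analytic subset of every Kuranishi space. By connectedness, this condition either holds for all marked surfaces or defines a nowhere dense subset of every Kuranishi space. In our theorems, \emph{very general} means unnodal and outside these countably many nowhere dense subsets. This definition gives the following lemma.

\begin{lemma}\label{lem:specialization}
Let $X$ be very general, let $X'$ be any Enriques surface, and let $\gamma\colon\Num(X)\to\Num(X')$ be a positive isometry. Every pair which is admissible for $(L,r)$ on $X$ is admissible for $(\gamma(L),r)$ on $X'$. \qed
\end{lemma}

\subsection{Two families of special surfaces}\label{sec:special}

We call a smooth curve of genus one \emph{transcendental} if its $j$-invariant is a transcendental number. This property is invariant under isogeny.

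\begin{example}[Lieberman, see \cite{MN}]\label{ex:lieberman}
For $i=1,2$, let $C_i$ be an elliptic curve with a point $\tau_i$ of order $2$. The involutions
\[
\nu(z_1,z_2)=(-z_1,-z_2),\qquad \iota(z_1,z_2)=(z_1+\tau_1,-z_2+\tau_2)
\]
generate a group $G\cong(\IZ/2\IZ)^2$ acting on $C_1\times C_2$. The involution $\iota$ acts freely on the Kummer surface of $C_1\times C_2$, and the quotient is an Enriques surface $X'$. The rational map $C_1\times C_2\dashrightarrow X'$ is \'etale away from the $2$-torsion points.

Choose $t_i\in C_i$ with $2t_i=\tau_i$. The images $F_1$ of $C_1\times\{t_2\}$ and $F_2$ of $\{t_1\}\times C_2$ are half-fibers, with $F_i\cong C_i/\langle\tau_i\rangle$. Their preimages are $C_1\times\{\pm t_2\}$ and $\{\pm t_1\}\times C_2$. In particular, $F_1.F_2=1$.
\end{example}

\begin{lemma}\label{lem:unnodal}
There is an unnodal Enriques surface with a transcendental half-fiber.
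\end{lemma}

\begin{proof}
In Example~\ref{ex:lieberman}, the normal bundle of $F_1$ has no cohomology, so $F_1$ extends uniquely over the Kuranishi space of $X'$. Its $j$-invariant is a non-constant holomorphic function there, because $C_1$ can vary. A very general point of the Kuranishi space has the required properties.
\end{proof}

The next proposition provides a $1$-degenerate $10$-sequence, in the terminology of \cite{MMV}. We use the base change construction of Kond\=o \cite{Kondo} and Hulek--Sch\"utt \cite{HS}.

\begin{proposition}\label{prop:chain}
There is an Enriques surface with a transcendental half-fiber $F$ and a chain $R_1,\dots,R_9$ of $(-2)$-curves of type $A_9$ such that $F.R_1=1$ and $F.R_i=0$ for $i\ge2$.
\end{proposition}

\begin{proof}
The rational elliptic surface $y^2+xy+s^3y=x^3$ has discriminant $s^9(1-27s^3)$ and a fiber of type $\mathrm I_9$ at $s=0$. Its $j$-invariant is a non-constant element of $\mathbb Q(s)$, and its Mordell--Weil group is $\IZ/3\IZ$. In the coordinates $Y=2y+x+s^3$ and $u=x/s$, its equation is
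\[
Y^2=s^2\,\Gamma(s,u),\qquad \Gamma(s,u)=4su^3+(u+s^2)^2.
\]
The plane quartic $\Gamma=0$ is irreducible, since there is no section of order $2$. It has countably many points with algebraic $s$-coordinate, and each of them lies on finitely many tangent lines. A very general tangent line $u=\alpha+\beta s$ avoids all these points. In particular it avoids the origin, so $\alpha\ne0$. Moreover,
\[
\Gamma(s,\alpha+\beta s)=(s-s_0)^2\,\delta(s),
\]
where $\delta$ is a quadratic polynomial with two distinct transcendental roots.

The base change $v^2=\delta(s)$ gives an elliptic K3 surface $\widetilde X$ with zero section $O$ and with a second section
\[
\Sigma\colon\quad x=s(\alpha+\beta s),\qquad Y=s(s-s_0)v.
\]
As $x$ is a polynomial of degree at most $2$ in $s$, the sections $\Sigma$ and $O$ are disjoint. The deck transformation maps $\Sigma$ to $-\Sigma$, so following it by the translation by $\Sigma$ gives an involution $\iota$. It preserves only the two ramified fibers, and acts on them by non-trivial translations. Hence $X'=\widetilde X/\iota$ is an Enriques surface. The image $F$ of a ramified fiber is a transcendental half-fiber. Since $\iota$ exchanges $O$ and $\Sigma$, their common image $R_1$ is a $(-2)$-curve with $F.R_1=1$.

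The two fibers of $\widetilde X$ over $s=0$ are exchanged by $\iota$. Let $\Theta_0,\dots,\Theta_8$ be the components of one of them in cyclic order, with $O$ meeting $\Theta_0$. The corresponding $A_8$-singularity of the Weierstrass model has tangent cone $y(y+x)=0$. Blowing it up once extracts the two ends $\Theta_1,\Theta_8$ of the chain, and these meet at the point given by the direction $x=y=0$. The section $\Sigma$ passes through the singularity in a different direction, because $\alpha\neq0$. So we may assume that $\Sigma$ meets $\Theta_1$. For $1\le i\le8$, we take $R_{i+1}$ to be the image of $\Theta_i$.
\end{proof}

\section{Multiplicities on the normal bundle of a half-fiber}

In this section, $F$ is a smooth curve of genus one, $\eta$ is a line bundle of order $2$ on $F$, and $S$ is the total space of $\eta$. For a line bundle $\cA$ on $F$ and a real number $H>0$, put
\[
U(\cA,H)=\bigoplus_{0\le j\le H}H^0(F,\cA\otimes\eta^{-j}).
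\]
We regard its elements as sections of the pullback of $\cA$ to $S$ which have degree at most $H$ on the fibers. For a point $p\in F$ and an integer $d\ge1$, let
\[
V(p,d,H)\subseteq U(\cO_F(dp),H)
\]
be the subspace of elements whose $j$-th component vanishes at $p$ to order at least $jd/H$, for every $j$.

Suppose that $F$ is a half-fiber on $X$ and that $\eta=\cO_F(F)$. A section of $kL$ vanishing to order exactly $j$ along $F$ has a non-zero \emph{leading term} in $H^0(F,kL|_F\otimes\eta^{-j})$.

\begin{lemma}\label{lem:normalcone}
In this situation, let $(k,M)$ be admissible for $(L,r)$. For any $r$ distinct points of $S$, some non-zero linear combination of leading terms of sections of $kL$ has multiplicity at least $M$ at each of them.
\end{lemma}

\begin{proof}
Blow up $F\times\{0\}$ in $X\times\mathbb A^1$ and remove the strict transform of $X\times\{0\}$. The result $\mathcal X$ is smooth over the $t$-line, with fiber $S$ over $0$ and fiber $X$ elsewhere. Choose a basis $(s_a)$ of $H^0(X,kL)$ with linearly independent leading terms, and let $j_a$ be the order of $s_a$ along $F$. Then $t^{-j_a}s_a$ is regular on $\mathcal X$ and restricts on $S$ to the leading term of $s_a$.

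Choose local sections of $\mathcal X\to\mathbb A^1$ through the given points. The fiberwise $(M-1)$-jets of the $t^{-j_a}s_a$ along these sections form a matrix which depends holomorphically on $t$. It has a non-trivial kernel for small $t\ne0$, hence also for $t=0$.
\end{proof}

We begin with a bound that holds for every $F$.

\begin{lemma}\label{lem:flags}
Let $\deg\cA=d\ge1$. There are $r$ distinct points of $S$ with the following property: if a non-zero element of $U(\cA,H)$ has multiplicity at least $M$ at all of them, then $M\le d+H/(2r)$.
\end{lemma}

\begin{proof}
Write $S=(\widetilde F\times\IC)/\iota$, where $\widetilde F\to F$ is the double cover defined by $\eta$ and $\iota(z,y)=(z+\tau,-y)$. Fix $z_0\in\widetilde F$ and take the images of $(z_0,1),\dots,(z_0,r)$.

Let $\cB$ be the pullback of $\cA$ to $\widetilde F$. The two filtrations of $H^0(\widetilde F,\cB)$ by the order of vanishing at $z_0$ and at $z_0+\tau$ have a common adapted basis $(e_i)$. The orders $\alpha_i,\beta_i$ of $e_i$ at these points satisfy $\alpha_i+\beta_i\le2d$. The given element pulls back to $\sum e_if_i(y)$ with $\deg f_i\le H$. By the choice of basis, $f_i$ vanishes to order at least $M-\alpha_i$ at $1,\dots,r$, and to order at least $M-\beta_i$ at $-1,\dots,-r$. Taking $f_i\ne0$, we get $H\ge r(2M-2d)$.
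\end{proof}

The sharp bound requires three more lemmas.

\begin{lemma}\label{lem:triangle}
Let $T\subset\IR^2$ be a triangle and let $A,A'$ be coprime integers. Let $W$ be the length of the image of $T$ under $(i,j)\mapsto Ai+A'j$, and put
\[
K=\{(\zeta^A,\zeta^{A'}):\zeta^n=1\}\subset(\IC^*)^2.
\]
If a non-zero Laurent polynomial $g(z,y)$ with exponents in $T$ has multiplicity at least $M$ at every point of $K$, then
\[
M\le\max\Big\{\frac Wn,\ \frac{2\area(T)}W\Big\}.
\]
\end{lemma}

\begin{proof}
After a monomial change of coordinates, $(A,A')=(1,0)$. The longest vertical chord of $T$ has length $C=2\area(T)/W$. For $0\le a\le C$, the vertical chords of length at least $a$ lie over an interval of length $W(1-a/C)$.

Write $g=(y-1)^ag_1$ with $g_1(z,1)\ne0$. If $z^i$ occurs in $g_1(z,1)$, then the coefficient of $z^i$ in $g$ is a non-zero multiple of $(y-1)^a$, so the chord over $i$ has length at least $a$. Hence $a\le C$, and $g_1(z,1)$ has at most $W(1-a/C)$ zeros in $\IC^*$, counted with multiplicity. On the other hand, it vanishes to order at least $M-a$ at each $n$-th root of unity. Thus
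\[
M\le\frac aC\cdot C+\Big(1-\frac aC\Big)\frac Wn.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:arithmetic}
Let $P,Q\ge1$ be real numbers such that $PQ$ is an even integer. Then there are coprime positive integers $A\le P$ and $B\le Q$, with $A$ odd, such that $A/P+B/Q\ge1$.
\end{lemma}

\begin{proof}
If $P\le2$ or $P\ge3$, let $A$ be the largest odd integer not exceeding $P$, and let $B$ be the largest power of $2$ not exceeding $Q$. Then $A\ge P/2$ and $B\ge Q/2$.

If $2<P<3$, take $A=1$ and $B=\lfloor Q\rfloor$. For $Q\ge2$ we have $A/P>1/3$ and $B/Q>2/3$. For $Q<2$ we have $PQ<6$, so $PQ\le4$ and $1/P+1/Q\ge2/\sqrt{PQ}\ge1$.
\end{proof}

\begin{lemma}\label{lem:theta}
Let $0<q<1$ and let $g=\sum c_iz^i$ be holomorphic on $\IC^*$. Suppose that $g(qz)=\kappa z^{-\delta}g(z)$, where $\delta\ge0$ is an integer and $|\kappa|=q^\alpha$. Then
\begin{equation}\label{eq:recursion}
|c_{i+\delta}|=q^{i-\alpha}|c_i|\quad\text{for all }i.
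\end{equation}
If $|c_i|\le1$ for all $i$, then $|c_i|\le q^{\dist(i,[\alpha,\alpha+\delta])}$ for all $i$.
\end{lemma}

\begin{proof}
Comparing coefficients gives \eqref{eq:recursion}. Apply it to $i$ if $i<\alpha$, and to $i-\delta$ if $i>\alpha+\delta$.
\end{proof}

Let $S^\circ\subset S$ be the complement of the zero section. An \emph{inversion} is an involution $\nu$ of $S^\circ$ which covers an involution of $F$ of the form $z\mapsto z_0-z$ and satisfies $\nu(ts)=t^{-1}\nu(s)$ for $t\in\IC^*$ and $s\in S^\circ$. In the notation of the proof of Lemma~\ref{lem:flags}, $(z,y)\mapsto(-z,1/y)$ induces an inversion. The next theorem is the technical core of the paper.

\begin{theorem}\label{thm:key}
Assume that $F$ is transcendental. Let $d,n,M$ be positive integers and let $H>0$. Put $\mu=\sqrt{dH/n}$, and suppose that
\[
\mu\le H,\qquad\mu\le2d,\qquad M>\mu.
\]
\begin{enumerate}
\item For every inversion $\nu$, there is a set $Z\subset S^\circ$ of $2n$ points, forming $n$ orbits of $\nu$, with the following property. For every $\cA$ of degree $d$, no non-zero element of $U(\cA,H)$ has multiplicity at least $M$ at all points of $Z$.
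\item For every $p\in F$, there is a set $Z\subset S^\circ$ of $n$ points such that no non-zero element of $V(p,d,H)$ has multiplicity at least $M$ at all points of $Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: the triangle.}
Put $P=H/\mu$ and $Q=2d/\mu$. Then $P,Q\ge1$ and $PQ=2n$. Choose $A,B$ as in Lemma~\ref{lem:arithmetic}. Since $A$ is odd, we can write $B=eA+2A'$ with $e\in\{0,1\}$ and $A'\in\IZ$. The integers $A$ and $A'$ are coprime. Let $K$ be the group of order $n$ defined in Lemma~\ref{lem:triangle}.

For $\ell\in[0,1]$, let $T$ be the triangle with vertices
\[
(-\ell d,0),\qquad((1-\ell)d,0),\qquad(eH/2,H).
\]
Its area is $dH/2=n\mu^2/2$. The function $Ai+A'j$ takes the values $-A\ell d$, $A(1-\ell)d$ and $BH/2$ at the vertices. Using $d=n\mu/P$ and $H/2=n\mu/Q$, we find
\[
W=\max\Big\{Ad,\ A\ell d+\frac{BH}2\Big\}
=n\mu\cdot\max\Big\{\frac AP,\ \ell\,\frac AP+\frac BQ\Big\}.
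\]
By the choice of $A$ and $B$, we have $W=n\mu$ for some $\ell\in[0,1]$. For this $\ell$, the bound of Lemma~\ref{lem:triangle} equals $\mu$. Since $M>\mu$, by continuity we can fix $\ell$ with $0<\ell<1$ such that the following holds.
\begin{itemize}
\item[$(*)$] No non-zero Laurent polynomial with exponents in a real translate of $T$ or of $-T$ has multiplicity at least $M$ at all points of $K$.
\end{itemize}

\emph{Step 2: reduction to Tate curves.}
A triple $(F,p,\eta)$ is the same as an elliptic curve with a point of order $2$. It can be written as $y^2=x(x^2+ax+1)$ with the point $(0,0)$, and $F$ is transcendental if and only if $a$ is. So all transcendental triples are conjugate under field automorphisms of $\IC$. Both assertions are invariant under conjugation, so it suffices to prove each of them for one transcendental triple.

For $0<q<1$, put $\lambda=-q^{-e/2}$ and
\[
F_q=\IC^*/q^\IZ,\qquad S_q=(\IC^*\times\IC)\big/\big((z,y)\sim(qz,\lambda y)\big).
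\]
Since $\lambda^2\in q^\IZ$ and $\lambda\notin q^\IZ$, the surface $S_q$ is the total space of a line bundle of order $2$ on $F_q$. The curve $F_q$ is transcendental for all but countably many $q$. It is therefore enough to treat $S_q$ for all sufficiently small $q$, with one choice of $p$ for each $q$.

\emph{Step 3: proof of (2).}
Let $p\in F_q$ be the image of $q^{-\ell}$, and let $Z$ be the image of $K$. The function
\[
\vartheta(z)=\prod_{i\ge0}(1-q^{i+\ell}z)(1-q^{i+1-\ell}z^{-1})
\]
has simple zeros exactly at the preimages of $p$, and $\vartheta(qz)=-q^{-\ell}z^{-1}\vartheta(z)$. As $q\to0$, it tends to $1$ locally uniformly on $\IC^*$. Put $\delta_j=\lfloor d(1-j/H)\rfloor$. The elements of $V(p,d,H)$ are the functions
\[
f=\sum_{0\le j\le H}\vartheta(z)^{d-\delta_j}g_j(z)\,y^j,
\qquad g_j(qz)=\lambda^{-j}(-q^{-\ell}z^{-1})^{\delta_j}g_j(z),
\]
with $g_j$ holomorphic on $\IC^*$. The interval which Lemma~\ref{lem:theta} attaches to $g_j$ is
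\[
I_j=\Big[\frac{ej}2-\ell\delta_j,\ \frac{ej}2+(1-\ell)\delta_j\Big],
\]
and $I_j\times\{j\}\subset T$.

Suppose that, for a sequence of values $q\to0$, there is a non-zero $f$ with multiplicity at least $M$ at all points of $K$. Scale $f$ so that the largest absolute value of a coefficient of one of the $g_j$ is $1$. By Lemma~\ref{lem:theta}, this maximum is attained at a lattice point of $T$, and the coefficient of $z^i$ in $g_j$ is bounded by $q^{\dist(i,I_j)}$. Hence a subsequence of the functions $f$ converges locally uniformly to a non-zero Laurent polynomial with exponents in $T$. The limit has multiplicity at least $M$ at all points of $K$, contradicting $(*)$.

\emph{Step 4: proof of (1).}
Put $\beta=\ell\big(e/2-(1-\ell)d/H\big)$ and $s_1=(q^{-\ell},q^\beta)$. Let $Z_q$ be the image of $K\cup s_1K$ in $S_q^\circ$. It consists of $2n$ points, because $0<\ell<1$. We claim that, for all small $q$, no non-zero element of any $U(\cA,H)$ with $\deg\cA=d$ has multiplicity at least $M$ at all points of $Z_q$.

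Otherwise there is such an element $f=\sum c_{ij}z^iy^j$, with $0\le j\le H$, for a sequence of values $q\to0$. It satisfies
\[
f(qz,\lambda y)=\kappa z^{-d}f(z,y),
\]
where $\kappa\in\IC^*$ depends on $\cA$. After multiplying $f$ by a power of $z$, we may assume that $|\kappa|=q^{\sigma-\ell d}$ with $0\le\sigma<1$. Passing to a subsequence, we may assume that $\sigma$ converges to some $\sigma_0$. Put
\[
a_j^-=\sigma+\frac{ej}2-\ell d\Big(1-\frac jH\Big),\qquad
a_j^+=\sigma+\frac{ej}2+(1-\ell)d\Big(1-\frac jH\Big).
\]
For real $j\in[0,H]$, the intervals $[a_j^-,a_j^+]$ sweep out the triangle $T_\sigma=T+(\sigma,0)$. The intervals $[a_j^+,a_j^-+d]$ sweep out a triangle $T'_\sigma$, which is a translate of $-T$.

Define $f'=\sum c'_{ij}z^iy^j$ by
\begin{equation}\label{eq:first}
c'_{ij}=q^{\ell(a_j^+-i)}c_{ij}.
\end{equation}
This is a constant multiple of $f(q^{-\ell}z,q^\beta y)$. So both $f$ and $f'$ have multiplicity at least $M$ at all points of $K$. By \eqref{eq:recursion}, we have $|c_{ij}|=q^{i-d-\alpha_j}|c_{i-d,j}|$ with $\alpha_j=\sigma+ej/2-\ell d$. Since $\ell a_j^++(1-\ell)(a_j^-+d)=\alpha_j+d$, it follows that
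\begin{equation}\label{eq:second}
|c'_{ij}|=q^{(1-\ell)(i-a_j^--d)}|c_{i-d,j}|.
\end{equation}

Scale $f$ so that the maximum of all the numbers $|c_{ij}|$ and $|c'_{ij}|$ is $1$, and put $\ell_0=\min\{\ell,1-\ell\}>0$. Reading each of \eqref{eq:first} and \eqref{eq:second} in both directions, we obtain
\[
|c_{ij}|\le q^{\ell_0\dist(i,[a_j^-,a_j^+])},\qquad
|c'_{ij}|\le q^{\ell_0\dist(i,[a_j^+,a_j^-+d])}.
\]
Thus, along a subsequence, $f$ and $f'$ converge locally uniformly to Laurent polynomials with exponents in $T_{\sigma_0}$ and $T'_{\sigma_0}$, respectively. The maximum $1$ is attained within a bounded set of indices, so one of the two limits is non-zero. This contradicts $(*)$ and proves the claim.

It remains to adapt $Z_q$ to the inversion $\nu$. The surface $S_q^\circ=(\IC^*)^2/\langle(q,\lambda)\rangle$ is a divisible group. Two inversions covering the same involution of $F_q$ differ by a constant factor, so $\nu(s)=s_0s^{-1}$ for some $s_0\in S_q^\circ$. Choose $t\in S_q^\circ$ with $t^2s_1=s_0$. Then $\nu$ exchanges $tK$ and $ts_1K$. Translation by $t$ permutes the spaces $U(\cA,H)$ with $\deg\cA=d$. Hence $Z=tZ_q$ has the required properties.
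\end{proof}

\section{Seshadri constants at very general points}\label{sec:proofs}

We now apply Theorem~\ref{thm:key} to the surfaces of Section~\ref{sec:special}. From here on, $X$ is very general.

\begin{proposition}\label{prop:range}
Let $L$ be ample, let $F$ be a half-fiber on $X$, and put $w=L.F$. Then $\eps(L;r)=\sqrt{L^2/r}$ in each of the following cases:
\begin{enumerate}
\item $L^2=4rw^2$,
\item $r$ is even and $4w^2/r\le L^2\le4rw^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $m=\sqrt{L^2/r}$ and let $(k,M)$ be admissible for $(L,r)$. By Lemma~\ref{lem:nef}, we must show that $M\le km$. By Lemmas~\ref{lem:transitive}, \ref{lem:specialization} and~\ref{lem:unnodal}, we may do so on an unnodal surface on which $F$ is transcendental.

If $kL-jF$ is effective, then it is nef, so $k^2L^2-2jkw\ge0$. Hence all leading terms of sections of $kL$ lie in $U(\cA,H)$, where
\[
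\cA=kL|_F,\qquad d=\deg\cA=kw,\qquad H=\frac{kL^2}{2w}.
\]
In case (1) we have $H=2rd$, and Lemmas~\ref{lem:normalcone} and~\ref{lem:flags} give $M\le2d=km$.

In case (2), write $r=2n$. Then $\sqrt{dH/n}=km$, and the two assumed inequalities say that $km\le H$ and $km\le2d$. If $M>km$, then Lemma~\ref{lem:normalcone} contradicts Theorem~\ref{thm:key}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We only need to prove the inequality $\ge$ in \eqref{eq:formula}. Choose a half-fiber $F$ with $w=L.F=\Phi(L)$.

Assume first that $L^2\ge4rw^2$. There is a rational number $t\ge0$ such that $L_0=L-tF$ has square $4rw^2$. As $L_0.F=w>0$, the class $L_0$ is ample. Proposition~\ref{prop:range}(1), applied to an integral multiple of $L_0$, gives $\eps(L_0;r)=2w$. Since $F$ is nef, $\eps(L;r)\ge2w$. This proves (3).

In cases (1) and (2), we may now assume that $L^2\le4rw^2$. The inequality $4w^2/r\le L^2$ holds by \eqref{eq:phi} if $r\ge4$, and by assumption if $r=2$. We conclude by Proposition~\ref{prop:range}(2).
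\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sequences}(1)]
We have $L^2=c(c-1)$. Put $m=\sqrt{c(c-1)/r}$ and let $(k,M)$ be admissible for $(L,r)$. It suffices to show that $M\le km$, because Lemma~\ref{lem:nef} then gives $\eps(L;r)=m$, and this implies \eqref{eq:formula}.

On the surface of Proposition~\ref{prop:chain}, the classes
\[
F,\quad F+R_1,\quad\dots,\quad F+R_1+\dots+R_9
\]
form an isotropic $10$-sequence. By Lemmas~\ref{lem:transitive} and~\ref{lem:specialization}, we may work on this surface, with
\[
L=c(F+R),\qquad R=\sum_{i=1}^{c-1}\Big(1-\frac ic\Big)R_i.
\]
We have $L.F=c-1$ and $L.R_i=0$ for $1\le i\le c-1$. In particular, $L$ is nef. Put $p=F\cap R_1$, $d=k(c-1)$ and $H=kc$. Since $k$ is even, $kL|_F\cong\cO_F(dp)$.

Consider a member $jF+D$ of $|kL|$, where $D$ is effective and does not contain $F$. From $L.D\ge0$ we get $j\le H$. Write $D=D_1+D_2$, where $D_1$ is supported on $R_1,\dots,R_{c-1}$ and $D_2$ contains none of these curves. For $1\le i\le c-1$ we have $R.R_i=-F.R_i$, hence
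\[
(D_1-jR).R_i\le(D+jF).R_i=0.
\]
The inverse of the Cartan matrix of $A_{c-1}$ has positive entries, so $D_1-jR$ is effective. Thus $D$ contains $R_1$ with multiplicity at least $j(1-1/c)=jd/H$. This shows that all leading terms of sections of $kL$ lie in $V(p,d,H)$.

Finally, $\sqrt{dH/r}=km$, and $km\le\min\{H,2d\}$ because $c-1\le c\le4(c-1)$. If $M>km$, then Lemma~\ref{lem:normalcone} contradicts Theorem~\ref{thm:key}(2) with $n=r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sequences}(2)]
Here $L^2=2ab$ and $\Phi(L)=\min\{a,b\}$. Put $m=\sqrt{2ab/r}$. By Theorem~\ref{thm:main}(3), we may assume that $m\le2\min\{a,b\}$. Let $(k,M)$ be admissible for $(L,r)$. As before, we must show that $M\le km$.

By Lemmas~\ref{lem:transitive} and~\ref{lem:specialization}, the pair $(k,M)$ is admissible for $(aF_1+bF_2,r)$ on every surface of Example~\ref{ex:lieberman}. Fix a transcendental curve $C_1$. Take $C_2=\IC^*/q^\IZ$, with coordinate $u$ and with $\tau_2=-1$. Put $d=kb$ and $H=2ka$. The pullback of $kL$ to $C_1\times C_2$ is $\cB\boxtimes\cO(H\cdot o_2)$, where $\cB=\cO(2d\cdot o_1)$ and $o_i$ is the origin of $C_i$. Its sections are the series
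\[
g(u)=\sum c_iu^i,\qquad c_i\in H^0(C_1,\cB),\qquad g(qu)=u^{-H}g(u).
\]
The action of $G$ is given by
\[
\nu(z,u)=(-z,1/u),\qquad\iota(z,u)=(z+\tau_1,-1/u).
\]
The same formulas define an action on $C_1\times\IP^1$.

Fix $r$ distinct free $G$-orbits in $C_1\times\IC^*$. For small $q$, their images in $C_1\times C_2$ are distinct free orbits. By admissibility, some non-zero $g$ has multiplicity at least $M$ at these $4r$ points. Choose a norm on $H^0(C_1,\cB)$ and scale $g$ so that $\max\|c_i\|=1$. The proof of Lemma~\ref{lem:theta} gives $\|c_i\|\le q^{\dist(i,[0,H])}$. Letting $q\to0$ along a subsequence, we obtain a non-zero section of $\cB\boxtimes\cO_{\IP^1}(H)$ with multiplicity at least $M$ at the $4r$ points. The existence of such a section is a closed condition. Hence it exists for any $r$ distinct free $G$-orbits in $C_1\times\IP^1$.

In the coordinate $y=(u-\sqrt{-1})/(u+\sqrt{-1})$ on $\IP^1$, we have
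\[
\nu(z,y)=(-z,-1/y),\qquad\iota(z,y)=(z+\tau_1,-y).
\]
So $S=(C_1\times\IC)/\iota$ is the total space of a line bundle $\eta$ of order $2$ on the transcendental curve $F=C_1/\langle\tau_1\rangle$, and $\nu$ induces an inversion of $S^\circ$. The bundle $\cB$ is the pullback of a bundle $\cA$ of degree $d$ on $F$. The decomposition into eigenspaces for $\iota$ reads
\[
H^0\big(C_1\times\IP^1,\cB\boxtimes\cO_{\IP^1}(H)\big)=U(\cA,H)\oplus U(\cA\otimes\eta,H).
\]

We have $\sqrt{dH/r}=km\le\min\{H,2d\}$. Suppose that $M>km$, and let $Z$ be the set given by Theorem~\ref{thm:key}(1) for $n=r$. Its preimage in $C_1\times\IP^1$ consists of $r$ free $G$-orbits. The sections with multiplicity at least $M$ at these points form a non-zero space, which is stable under $\iota$. An eigenvector in this space lies in $U(\cA,H)$ or in $U(\cA\otimes\eta,H)$. This contradicts the choice of $Z$.
\end{proof}

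\begin{proof}[Proof of Corollary~\ref{cor:irrational}]
An unnodal Enriques surface has a $10$-sequence, and every $3$-sequence on it extends to one \cite{Cossec}. So (1) follows from Theorem~\ref{thm:sequences}(1) with $r=1$ and $c=3,10$.

By Theorem~\ref{thm:sequences}(2), we have $\eps(aF_1+bF_2;x)=\sqrt{2ab}$ whenever $1/2\le b/a\le2$. Given a positive integer $N$, we can choose $b/a$ in this interval to be $2N$ times a rational square. This gives (2). As the nef cone is closed, the classes $2F_1+t^2F_2-2tE_1$ are nef for all real $t\in[1,2]$. They have square zero, which gives (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nagata}]
Since $X$ is unnodal and $C$ is not contained in a fiber, we have $C^2>0$ and $C$ is ample. If $C^2\le4r\Phi(C)^2$, then Theorem~\ref{thm:main} gives
\[
\sum_i\mult_{x_i}C\le\frac{C^2}{\eps(C;r)}=\sqrt{r\,C^2}.
\]
Otherwise, choose a half-fiber $F$ with $C.F=\Phi(C)$. Intersecting $C$ with the member of $|2F|$ through $x_i$ shows that $\mult_{x_i}C\le2\Phi(C)<\sqrt{C^2/r}$ for every $i$.
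\end{proof}

\begin{remark}
The parity assumption in Theorem~\ref{thm:main} comes from Step~4 of the proof of Theorem~\ref{thm:key}, where the exponents are divided into two triangles of equal area. The two parts of Theorem~\ref{thm:sequences} avoid it in different ways. In the first, the chain of $(-2)$-curves removes one of the triangles. In the second, each point of the Enriques surface contributes to both.
\end{remark}

\end{document}
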